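# Extended states on hyperbolic space: purely absolutely continuous spectrum for random and periodic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a bounded stationary potential on $\mathbb H^{n+1}$, $n\ge1$, whose underlying group action has a spectral gap. Examples are Anderson potentials with any bounded single-site law, bounded Poisson potentials, and potentials periodic under a lattice. We prove that the spectrum of $\Delta+V$ almost surely contains a half-line on which it is purely absolutely continuous. At weak coupling the half-line begins arbitrarily close to the bottom of the free spectrum.

## 1. Introduction

### 1.1 The problem and previous results

Let $X=\mathbb H^{n+1}$, and let $\Delta\ge0$ be its Laplacian, with spectrum $[n^2/4,\infty)$. Does absolutely continuous (a.c.) spectrum survive the addition of a non-decaying random or periodic potential?

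*Random potentials.* Klein [Kl] proved purely a.c. spectrum at weak disorder on regular trees. Other proofs and extensions are in [ASW, FHS, KLW, AW, DS].

The strongest result I know in a hyperbolic geometry that is not built from a tree is due to Becker and Oltman [BO]. They treat the hyperbolic square lattice and its products with $\mathbb Z^d$, with single-site laws that have a density. They obtain purely a.c. spectrum on an energy set of positive measure. They obtain intervals for truncated Cauchy laws and perturbations of them.

A preprint released by OpenAI in October 2026 claims purely a.c. spectrum on an interval at weak disorder on $\mathbb Z^d$, $d\ge3$; see the account in [ES, Appendix B]. All these results concern discrete operators, and none applies to $X$.

*Periodic potentials.* In Euclidean space the spectrum is purely a.c. (Thomas [Th]). In dimension at least two it contains a half-line (the Bethe–Sommerfeld conjecture, proved for smooth potentials by Parnovski [Pa]). These proofs use Floquet theory for an abelian group.

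On $X$, Karp and Peyerimhoff [KP] estimated the lengths of gaps. A generalized Bethe–Sommerfeld conjecture for covering spaces is stated in [Ma]. For the graphs of regular hyperbolic tilings, absence of eigenvalues was proved in [HT]. Absolute continuity on $\mathbb H^2$ is described as open in [QM], even for small bumps placed along a lattice orbit.

### 1.2 Results

Let $G=SO_0(n+1,1)$, and let $K$ be the stabilizer of a point $o\in X$. Let $G$ act measurably on a standard probability space $(\Omega,\mathbb P)$, preserving $\mathbb P$. We assume throughout that the action has a **spectral gap**: the space $L^2_0(\Omega)$ of mean-zero functions has no almost invariant vectors.

A **stationary potential** is a bounded measurable real function on $\Omega\times X$ with $V_{g\omega}(gp)=V_\omega(p)$. Put $H_\omega=\Delta+V_\omega$.

**Theorem 1.** For each $k_0>0$ there is $c>0$, depending only on $n$, $k_0$ and the action, with the following property. Suppose that $k_1\ge k_0$ and
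$$\sup|V|\le \frac{c\,k_1}{\log(e+k_1)} .$$
Then almost surely the spectrum of $H_\omega$ contains $(n^2/4+k_1^2,\infty)$ and is purely absolutely continuous there.

This follows from two resolvent bounds. Let $B(p)$ be the ball about $p$ whose radius $R_0=R_0(n)$ is fixed in §2.

**Theorem 2.** There are $c,C>0$, with the same dependence, such that the following holds. Let $k\ge k_0$, and let $\sup|V|$ and $\eta'>0$ be at most $ck/\log(e+k)$. Then for $z=n^2/4+k^2+i\eta'$,
$$\mathbb E\,\|1_{B(o)}(H_\omega-z)^{-1}1_{B(o)}\|^2\le \frac C{k^{2}},\qquad \mathbb E\,\|1_{B(o)}\operatorname{Im}(H_\omega-z)^{-1}1_{B(o)}\|\ge \frac1{Ck}.$$

**Corollary 3.** Let $\Gamma\subset G$ be a lattice. Theorem 1 applies to:

1. every bounded real $\Gamma$-periodic potential;
2. the Anderson model $V=\sum_{\gamma\in\Gamma}\omega_\gamma\, u(\gamma^{-1}\cdot)$, where $u$ is real, $\sum_\gamma|u(\gamma^{-1}\cdot)|$ is bounded, and the $\omega_\gamma$ are real, bounded and i.i.d.;
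3. every stationary potential over a homogeneous Poisson process on $X$.

*Proof.* In cases 1 and 2, let $\Omega_0$ be a point or the product space, respectively. Put $\Omega=(G\times\Omega_0)/\Gamma$ and $V_{[g,\omega]}(p)=V_\omega(g^{-1}p)$. The resulting operators are unitarily equivalent to the original ones, and
$$L_0^2(\Omega)=L^2_0(G/\Gamma)\oplus\operatorname{Ind}_\Gamma^G L^2_0(\Omega_0).$$
The first summand has a spectral gap [KM, §3.2]. The space $L_0^2(\Omega_0)$ has an orthonormal product basis that $\Gamma$ permutes with finite stabilizers. Hence the second summand embeds in a multiple of $L^2(G)$, which has a gap because $G$ is not amenable.

In case 3 the chaos expansion embeds $L^2_0(\Omega)$ in $\bigoplus_{j\ge1}L^2(X^j)$, and so again in a multiple of $L^2(G)$. ∎

Thus these models have purely a.c. spectrum on $(n^2/4+k_0^2,\infty)$ at weak coupling, and on a half-line at **every** coupling. Bernoulli disorder and dimension two are included. Case 1 gives the half-line form of the Bethe–Sommerfeld property for scalar potentials on $X$. I make no claim about energies below the stated threshold, unbounded potentials, or discrete lattices.

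### 1.3 Method

Our method resembles the scheme of Melrose, Sá Barreto and Vasy [MSV]. They construct a high-energy parametrix that is uniform on the 0-double space of Mazzeo and Melrose [MM], and whose error decays rapidly at one side face. They then glue it, following [DV], to a model with complex absorption.

Their potentials decay at infinity. Ours do not, so we run our parametrix only to depth $O(\log k)$ and estimate what remains by the unknown quantity itself. The one-sided decay makes the contributions of different cells almost orthogonal. We then glue in absorbing models at $M$ separated depths. Each one replaces the remainder by a function in a different frequency band, so averaging gains a power of $M$. This closes the estimate.

Gaining by averaging over descendants is familiar from trees [ASW, FHS]. A spectral gap for the action on the environment is also used, differently, in [BO].

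## 2. An observability constant

Constants $C$ depend only on $n$, $k_0$ and the action. Subscripts indicate further dependence. No constant depends on $k$, $\eta$, $V$ or $\omega$. Fix $k\ge k_0$ and put
$$A=2n,\qquad N=20n,\qquad m=4n\log(e+k),\qquad \frac1r=\frac12-\frac1m .$$
Then $m\ge4n$, $2<r\le4$ and $k^{1/m}\le e$. We assume
$$|V|\le\epsilon k,\qquad 0<\eta\le\epsilon,\qquad \epsilon=c_0/m,$$
where $c_0\in(0,1)$ is chosen last. Write $T_-=\max(-T,0)$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and let $\chi_T(t)=\chi(t-T)$.

Use half-space coordinates $p=(x,y)$ with $o=(0,1)$, and call $t=-\log y$ the *depth*. We identify a function $u$ on $X$ with $y^{-n/2}u$ on $(\mathbb R^{n+1},dx\,dt)$. This preserves $L^2$ norms and the bilinear pairing $\int uv$. Then
$$P:=k^{-1}\big(H_\omega-\tfrac{n^2}4-k^2\big)=\mathcal L_{D_x}+V/k,\qquad \mathcal L_\xi=k^{-1}\big(-\partial_t^2-k^2+|\xi|^2e^{-2t}\big).$$

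For $p'=(x',y')$ define
$$\rho_{p'}(p)=\frac{y'}{(y'^2+y^2+|x-x'|^2)^{1/2}},\qquad \beta_{p'}(p)=\frac y{y+y'},$$
$$\mu_{p'}(\psi)^2=\int\rho_{p'}^{2A}\Big(\eta|\psi|^2+\frac{|P\psi|^2}{\eta+\beta_{p'}}\Big).$$
The function $\rho$ defines the right face of the 0-double space. Write $\langle p\rangle=1/\rho_o(p)$ and $\beta=\beta_o=(1+e^t)^{-1}$. Note that $2\cosh d(o,p)=\langle p\rangle^2/y$.

Set
$$q^\infty(\omega)=\sup_{0\ne\psi\in C_c^\infty}\frac{\|\psi\|_{L^2(B(o))}}{\mu_o(\psi)},\qquad q(\omega)=\sup_{\theta\in K}q^\infty(\theta\omega).$$
The second supremum amounts to rotating the weights, so both suprema can be taken over countable sets. Clearly $q\le C\eta^{-1/2}$.

Any $K$-invariant random variable $F$ defines a field on $X$ by $F_\omega(go)=F(g^{-1}\omega)$. By covariance, in every system of half-space coordinates,
$$\|\psi\|_{L^2(B(p))}\le q_\omega(p)\,\mu_p(\psi).\tag{1}$$
By density this holds for all $\psi\in H^2(X)$.

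**Proposition 4.** For all sufficiently small $c_0$, we have $\mathfrak q:=\|q\|_{L^{2m}(\Omega)}\le C$, with $C$ independent of $c_0$.

This is proved in §6. We work with the dual seminorm
$$\mathcal N(F)=\sup\Big\{\Big|\int F\psi\Big|:\ \psi\in C_c^\infty,\ \mu_o(\psi)\le1\Big\}.$$
Thus $q^\infty$ is the supremum of $\mathcal N(f)$ over unit vectors $f\in L^2(B(o))$. Since $P$ is real, $\mathcal N(\bar F)=\mathcal N(F)$. Integration by parts and Cauchy–Schwarz give
$$\mathcal N(P\phi)+\mathcal N(\eta\phi)\le2\,\|\langle p\rangle^A(\eta+\beta)^{1/2}\phi\|_2.\tag{2}$$

### Layers and cells

For real $T$, *layer $T$* is the set $\{T\le t\le T+1\}$. Tile $\mathbb R^n$ by a grid of cubes $I$ of side $e^{-T}$, with centres $x_I$. Let $p_I$ be the point with $x=x_I$, $y=e^{-T}$. The *cells* $\hat I=I\times[T,T+1]$ are all isometric. Let $R_0$ be an integer larger than their diameter.

For a Hilbert-space-valued function $F$ on $\mathbb R^n$ put
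$$|F|_T=e^{nT/m}\Big(\sum_I\langle p_I\rangle^{2Ar}\|F\|^r_{L^2(I)}\Big)^{1/r},\qquad |F|_*=\|\langle x\rangle^{2A}F\|_{L^r}.$$
For $T\le T'$, Hölder's inequality and the inclusion $\ell^2\subset\ell^r$ give
$$|F|_T\le Ce^{2AT_-}\min(|F|_{T'},|F|_*),\qquad |F|_{T'}\le Ce^{n(T'-T)/m}|F|_T.\tag{3}$$
For a function $F(x,t)$, let $\|F\|_T$ be the norm $|\cdot|_T$ of its restriction to layer $T$, regarded as $L^2_t$-valued.

Let $\nu_T$ be the $K$-invariant probability measure on $X$ proportional to $1_{d(o,p)\ge T}\,e^{-2n\,d(o,p)}\,d\mathrm{vol}$. The formula for $\cosh d(o,p)$ shows that each cell of layer $T$ satisfies
$$e^{-nT}\langle p_I\rangle^{-4n}\le C\,\nu_T(\hat I).\tag{4}$$
Define the $K$-invariant random variable
$$Q_T=\Big(\int q_\omega^m\,d\nu_T\Big)^{1/m}.$$
By Jensen's inequality, $\|Q_T\|_{L^{2m}}\le\mathfrak q$.

**Lemma 5.** If $F$ is supported in layer $T$, then
$$\mathcal N(F)\le CQ_T\|F\|_T,\qquad \|\langle p\rangle^AF\|_2\le C\|F\|_T .$$

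*Proof.* The triangle inequality gives
$$\frac{\langle p\rangle\,\rho_{p_I}(p)}{\langle p_I\rangle}\le\rho_{p_I}(p)+\frac{e^{-T}}{\langle p_I\rangle}\le\langle e^T(x-x_I)\rangle^{-1}+\langle e^Tx_I\rangle^{-1}.$$
The $2A$-th powers of the right side have a bounded sum over $I$. Also $\beta\le e^{T_-}\beta_{p_I}\le\langle p_I\rangle\beta_{p_I}$. Therefore
$$\sum_I\langle p_I\rangle^{-2A-1}\mu_{p_I}(\psi)^2\le C\mu_o(\psi)^2 .$$

For $p\in\hat I$ the seminorms $\mu_p$ and $\mu_{p_I}$ are comparable. So (1) gives $\|\psi\|_{L^2(\hat I)}\le Cq_I\mu_{p_I}(\psi)$, where $q_I=\inf_{\hat I}q_\omega$. By Cauchy–Schwarz and then Hölder,
$$\mathcal N(F)\le C\Big(\sum_I\langle p_I\rangle^{2A+1}q_I^2\|F\|^2_{L^2(\hat I)}\Big)^{1/2}\le C\|F\|_T\Big(\sum_Ie^{-nT}\langle p_I\rangle^{-(A-\frac12)m}q_I^m\Big)^{1/m}.$$
Since $(A-\frac12)m\ge4n$, the first claim follows from (4). The same Hölder inequality with $q_I=1$ gives the second. ∎

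**Lemma 6.** Let $\sigma(\xi)$ be a smooth function whose values are operators between Hilbert spaces. Suppose its derivatives of orders $0,\dots,N$ are bounded by $\varsigma$. For $T\ge-R_0$,
$$|\sigma(e^{-T}D_x)F|_T\le C\varsigma|F|_T .$$
If $\sigma$ is also supported in $|\xi|\le\Xi$, where $\Xi\ge1$, then
$$|\sigma(e^{-T}D_x)F|_*\le C\varsigma\,\Xi^{2n/m}|F|_T .$$

*Proof.* Rescale to unit cubes. Between cubes $I',I$ at distance $\ell$, the $L^2$ operator norm is at most $C\varsigma\langle\ell\rangle^{-N}$. For large $\ell$ this follows by commuting $N$ times with a coordinate $x_i$ that separates the cubes, and expanding $(x_i-x_i')^{-N}$ in a power series about their centres.

Under the support assumption the kernel is bounded by $C\varsigma\Xi^n\langle x-x'\rangle^{-N}$. Interpolating between $L^2(I)$ and $L^\infty(I)$ bounds the norm from $L^2(I')$ to $L^r(I)$ by $C\varsigma\Xi^{2n/m}\langle\ell\rangle^{-N}$.

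The weights of the two cubes have ratio at most $C\langle\ell\rangle^{2A}$, and $N>2A+n$. Young's inequality on $\ell^r(\mathbb Z^n)$ finishes the proof. ∎

## 3. A one-sided parametrix

Fix a depth $s\ge1$ with $\epsilon s\le1$. For an amplitude $b(x)$ define the sources
$$\mathcal S^\pm b=b(x)\,[\mathcal L_0,\chi_s]\,e^{\pm ikt}.$$
They lie in layer $s$, so Lemma 5 and (3) give
$$\mathcal N(\mathcal S^\pm b)\le CQ_s|b|_*.\tag{5}$$

For a function $u(t)$ put $\alpha_\pm[u]=\frac12e^{\mp ikt}\big(u\pm u'/(ik)\big)$. Then $u=\sum_\pm\alpha_\pm e^{\pm ikt}$ and $u'=\sum_\pm\pm ik\,\alpha_\pm e^{\pm ikt}$. Moreover
$$\alpha_\pm'=\pm\tfrac i2e^{\mp ikt}\mathcal L_0u,\qquad \big(|\alpha_+|^2-|\alpha_-|^2\big)'=-\operatorname{Im}(\bar u\,\mathcal L_0u).\tag{6}$$

**Lemma 7.** For each $\delta\in(0,1)$ there are deterministic linear functionals $\mathcal A^\pm(\xi)$ on $L^2(0,1)$ with the following properties.

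(a) They are smooth in $\xi$ and supported in $|\xi|\le C_\delta k$. Their derivatives of orders $0,\dots,N$ are bounded by $C_\delta$, and
$$\mathcal A^\pm(0)f=\pm\tfrac i2\int e^{\mp ikt}f\,dt .$$

(b) Let $-R_0\le T\le s-2$. For $F$ supported in layer $T$, put
$$\mathcal A_T^\pm F=e^{\mp ikT}\mathcal A^\pm(e^{-T}D_x)F(\cdot,T+\cdot).$$
Then $|\mathcal A^\pm_TF|_*\le C_\delta\|F\|_T$, and
$$\mathcal N\Big(F-\sum_\pm\mathcal S^\pm\mathcal A^\pm_TF\Big)\le W\,\|F\|_T .$$
Here $W$ is a $K$-invariant random variable that does not depend on $F$, and
$$\|W\|_{L^{2m}}\le C_\delta+\big(\delta+C_\delta\,\epsilon s+C_\delta\, ke^{-2(s-T)}\big)\mathfrak q .$$

*Proof.* We solve $\mathcal L_\xi u=f$ in three overlapping ranges of $\upsilon=|\xi|/k$. Let $\Theta\ge11$ be large. For $l\ge0$ use the norms
$$\|f\|_{\mathcal B_l}=\sum_{j\in\mathbb Z}e^{lj_-}\|f\|_{L^2(j,j+1)},\qquad\|u\|_{\mathcal U_l}=\sup_{j\in\mathbb Z} e^{lj_-}\|(u,u'/k)\|_{L^2(j,j+1)}.$$
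The energy $\mathcal E=|u'/k|^2+(1-\upsilon^2e^{-2t})|u|^2$ satisfies
$$\mathcal E'=2\upsilon^2e^{-2t}|u|^2-2\operatorname{Re}(f\bar u'/k).\tag{7}$$

*Range I: $\upsilon\le\frac12$.* For $f$ supported in $t\ge0$, take the solution that vanishes for $t\le0$. On $t\ge0$ the energy is comparable to $|u|^2+|u'/k|^2$. By (7) and Gronwall's inequality, $\|u\|_{\mathcal U_l}\le C\|f\|_{\mathcal B_l}$.

*Range II: $\frac14\le\upsilon\le2\Theta$.* Take the solution that decays at $-\infty$ and has $\alpha_-(+\infty)=0$. It exists and is unique for compactly supported $f$. Indeed, the decaying homogeneous solution is the real Bessel function $K_{ik}(|\xi|e^{-t})$, which is linearly independent of the solution asymptotic to $e^{ikt}$.

Put $\mathcal I=\int|f|(|u|+|u'/k|)$. By (6), $\mathcal E(+\infty)=2|\alpha_+(+\infty)|^2\le2\mathcal I$. Integrating (7) gives
$$\int\upsilon^2e^{-2t}|u|^2+\sup|\mathcal E|\le C\mathcal I .$$
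Since $|u'/k|^2+|u|^2=\mathcal E+\upsilon^2e^{-2t}|u|^2$, we obtain $\|u\|_{\mathcal U_0}\le C\|f\|_{\mathcal B_0}$.

For $l>0$ we use Agmon's argument. Let $\vartheta=e^{-lt}(1-\chi_{t_0})$, with $t_0=t_0(l,k_0)$ so negative that $\upsilon^2e^{-2t}\ge2+2l^2/k_0^2$ on the support of $\vartheta$. Pairing the equation with $\vartheta^2\bar u/k$ gives
$$\|(\vartheta u)'/k\|_2^2+\|\vartheta u\|_2^2\le C_l\|u\|_{\mathcal U_0}^2+k^{-1}\|\vartheta f\|_2\|\vartheta u\|_2 .$$
Hence $\|u\|_{\mathcal U_l}\le C_l\|f\|_{\mathcal B_l}$. The solution operator extends to $\mathcal B_l$ by density.

In ranges I and II, the $\xi$-derivatives of $\mathcal L_\xi$ are $e^{-2t}$ times coefficients bounded by $C_\Theta$. They therefore map $\mathcal U_{l+3}$ boundedly to $\mathcal B_l$. By the resolvent identity, the solution operators $L^2(0,1)\to\mathcal U_l$ are smooth in $\xi$, with derivatives up to order $N$ bounded by $C_{\Theta,l}$.

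*Range III: $\upsilon\ge\Theta$.* On $[-1,2]$ we have $|\xi|^2e^{-2t}-k^2\ge|\xi|^2/C$. The Dirichlet solution $u_D$ on this interval therefore satisfies
$$|\xi|^2\|u_D\|_2+|\xi|\,\|u_D'\|_2\le Ck\|f\|_2 .$$
Differentiating the equation gives the same bounds for its $\xi$-derivatives. Take $u=\tilde\chi u_D$, where $\tilde\chi\in C_c^\infty(-1,2)$ equals $1$ on $[0,1]$. For $f\in L^2(0,1)$, the error $[\mathcal L_0,\tilde\chi]u_D$ and its $\xi$-derivatives up to order $N$ have norm at most $C\Theta^{-1}\|f\|_2$.

*The amplitudes.* Patch the three solutions with a smooth partition of unity in $\xi/k$ whose derivatives are bounded independently of $\Theta$. Let $u_\xi$ be the part coming from ranges I and II, and define
$$\mathcal A^\pm(\xi)f=\alpha_\pm[u_\xi](+\infty).$$
For $t\ge1$ we have $\mathcal L_0u_\xi=-k^{-1}|\xi|^2e^{-2t}u_\xi$. So (6) gives
$$\big|\partial_\xi^\gamma\big(\alpha_\pm[u_\xi](t)-\mathcal A^\pm(\xi)f\big)\big|\le C_\Theta\, ke^{-2t}\|f\|_2\qquad(t\ge1,\ |\gamma|\le N).\tag{8}$$
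Letting $t\to\infty$ and using the $\mathcal U_0$ bounds gives the bounds in (a). The formula at $\xi=0$ follows from (6). Lemma 6 and $k^{1/m}\le e$ give the bound on $|\mathcal A_T^\pm F|_*$.

*The remainder.* Apply the patched solution operator to $F$, with $\xi=e^{-T}D_x$ and with $t$ shifted by $T$. This gives $\phi$ with $\mathcal L_{D_x}\phi=F+F_1$, where $F_1$ is supported in layers $T-1,T,T+1$. Lemma 6 and (3), with $l=2A+1$, give
$$\|F_1\|_{T+j}\le C\Theta^{-1}\|F\|_T,\qquad\|\phi\|_{T+j}\le C_\Theta e^{-j_-}\|F\|_T\qquad(j\in\mathbb Z).$$
For $j\ge2$ only ranges I and II contribute, so the second part of Lemma 6 applies there. In the same way, (8) gives
$$[\mathcal L_0,\chi_s]\phi=\sum_\pm\mathcal S^\pm\mathcal A_T^\pm F+F_2,\qquad\|F_2\|_s\le C_\Theta\, ke^{-2(s-T)}\|F\|_T .$$

Let $\phi_1=(1-\chi_s)\phi$. Then
$$F-\sum_\pm\mathcal S^\pm\mathcal A_T^\pm F=P\phi_1-k^{-1}V\phi_1-F_1+F_2 .$$
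By (2) and the second part of Lemma 5, $\mathcal N(P\phi_1)\le C_\Theta(1+\eta s)^{1/2}\|F\|_T$. Apply the first part of Lemma 5 to the other terms, layer by layer. They contribute $\|F\|_T$ times a deterministic combination of the variables $Q_{T'}$, whose coefficients sum to at most
$$C\Theta^{-1}+C_\Theta\,\epsilon s+C_\Theta\, ke^{-2(s-T)}.$$
Choose $\Theta$ so that $C\Theta^{-1}\le\delta$. ∎

## 4. Mixing

We use the following standard consequence of the spectral gap, which goes back to Cowling, Howe, Moore and Katok–Spatzier; see [KM, Theorem 3.4]. There are $\kappa>0$ and an integer $l$ such that
$$|\operatorname{Cov}(F_1\circ g,F_2)|\le Ce^{-\kappa\, d(o,go)}\,\|(1+\Delta_K)^lF_1\|_2\,\|(1+\Delta_K)^lF_2\|_2.\tag{9}$$
Here $\Delta_K$ is the Laplacian of $K$, acting on $L^2(\Omega)$.

Apply (9) to the $K$-invariant functions $q^m$ and $Q_s^m$, and integrate against $\nu_s$. This gives $\operatorname{Var}(Q_s^m)\le Ce^{-\kappa s}\mathfrak q^{2m}$. With $\tilde Q=|Q_s^m-\mathbb Eq^m|^{1/m}$, it follows that
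$$Q_s\le\mathfrak q+\tilde Q,\qquad\|\tilde Q\|_{L^{2m}}\le Ce^{-\kappa s/(2m)}\mathfrak q.\tag{10}$$

Let $|g|$ be the distance from $g$ to the identity in a left-invariant Riemannian metric. For $0<\gamma\le1$ put
$$\|Z\|_{C^\gamma}=\sup|Z|+\sup_{\omega,\ 0<|g|\le1}\frac{|Z(g^{-1}\omega)-Z(\omega)|}{|g|^\gamma}.$$
Mollifying over $K$ and optimizing the scale shows that (9) holds with these norms on the right, with constants and rate depending on $\gamma$.

Let $g_{x,T}\in G$ be the map $(x',y')\mapsto(x+e^{-T}x',e^{-T}y')$. Fix an even Schwartz function $\varphi$ with $\hat\varphi=1$ on $|\xi|\le1$ and $\hat\varphi=0$ on $|\xi|\ge2$. In particular $\int\varphi=1$.

**Lemma 8.** For $L\ge0$ put
$$Y(\omega)=\int\varphi(x)Z(g_{x,L}^{-1}\omega)\,dx,\qquad Y^*(\omega)=\sup_{d(o,go)\le R_0}|Y(g^{-1}\omega)-\mathbb EZ| .$$
Then $Y^*$ is $K$-invariant, and $\mathbb E(Y^*)^2\le C_\gamma e^{-\kappa'L}\|Z\|_{C^\gamma}^2$ for some $\kappa'=\kappa'(\gamma)>0$.

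*Proof.* This is Margulis's thickening argument. Normalize $\|Z\|_{C^\gamma}=1$. We first show that $Y$ is Hölder, uniformly in $L$.

Let $\varrho\ge1$, and let $|g|$ be small compared with a large negative power of $\varrho$. On $|x|\le\varrho$, the boundary map $x\mapsto gx$ is within $C\varrho^C|g|$ of the identity in $C^1$. The element $g_{gx,0}^{-1}\,g\,g_{x,0}$ fixes the boundary point $0$ and has size at most $C\varrho^C|g|$. The map $\operatorname{Ad}(g_{0,L}^{-1})$ is bounded on the Lie algebra of the stabilizer of $0$, uniformly in $L\ge0$. Hence
$$g\,g_{x,L}=g_{gx,L}\,g',\qquad|g'|\le C\varrho^C|g| .$$
Change variables $x\mapsto gx$ on $|x|\le\varrho$, and estimate the tails directly. This gives
$$|Y(g^{-1}\omega)-Y(\omega)|\le C(\varrho^{-1}+\varrho^C|g|^\gamma).$$
Taking $\varrho$ to be a small negative power of $|g|$ yields $\|Y\|_{C^{\gamma'}}\le C_\gamma$ for some $\gamma'>0$.

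Since $d(o,g_{x,L}o)\ge L$, the Hölder form of (9) gives
$$\operatorname{Var}Y=\int\varphi(x)\operatorname{Cov}(Z\circ g_{x,L}^{-1},Y)\,dx\le C_\gamma e^{-\kappa_1L}$$
for some $\kappa_1>0$. Now cover the compact set $\{g:d(o,go)\le R_0\}$ by a net of mesh $\varsigma$. Then
$$\mathbb E(Y^*)^2\le C_\gamma\big(\varsigma^{2\gamma'}+\varsigma^{-\dim G}e^{-\kappa_1L}\big).$$
Optimizing in $\varsigma$ proves the bound. The $K$-invariance is clear from the definition. ∎

## 5. The absorbing model

The next estimate is of Combes–Thomas type [CT]. It holds for every $\omega$ and is uniform as $\eta\to0$, because the gradient of the weight decays as fast as the absorber.

**Lemma 9.** There is $\Lambda=\Lambda(n,k_0)>0$ such that $R_\omega=(P-i\eta-i\Lambda\beta)^{-1}$ has the following property. If $u=R_\omega f$, $x_0\in\mathbb R^n$ and $w=\langle(x-x_0,y)\rangle^A$, then
$$\int w^2\big((\eta+\beta)|u|^2+\beta k^{-2}|\nabla u|^2\big)\le C\int w^2\beta^{-1}|f|^2 .$$

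*Proof.* Work on $X$, with the hyperbolic gradient. We have $|\nabla w|\le2A\beta w$ and $|\nabla\beta|\le\beta$. The first bound persists if $w$ is truncated at a constant, so by monotone convergence we may assume that $w$ is bounded. Put
$$\mathsf u=\|w\beta^{1/2}u\|_2,\qquad\mathsf v=k^{-1}\|w\beta^{1/2}\nabla u\|_2,\qquad\mathsf f=\|w\beta^{-1/2}f\|_2 .$$

Pair the equation with $w^2\beta\bar u$ and take real parts:
$$k\mathsf v^2\le(4A+1)\mathsf{uv}+Ck\mathsf u^2+\mathsf{fu}.$$
So $\mathsf v\le C_1(\mathsf u+\mathsf f)$, with $C_1$ independent of $\Lambda$. Next pair with $w^2\bar u$ and take imaginary parts:
$$\eta\|wu\|_2^2+\Lambda\mathsf u^2\le4A\,\mathsf{uv}+\mathsf{fu}.$$
The choice $\Lambda=4AC_1+1$ gives the claim. ∎

Since $k\ge k_0$, the lemma also holds in the $(x,t)$ representation with $\nabla=(\partial_t,e^{-t}\nabla_x)$.

Let $v_0(t)$ solve $(\mathcal L_0-i\Lambda\beta)v_0=0$ with $(\alpha_+,\alpha_-)\to(1,0)$ at $+\infty$. By (6) and Gronwall's inequality,
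$$|\alpha_+[v_0]-1|+|\alpha_-[v_0]|\le Ce^{-t}\qquad(t\ge0).$$
Put $h=[\mathcal L_0,\chi]v_0$, regarded as a function of $(x,t)$. It is supported in layer $0$, with $|h|\le C$ and $|\partial_th|\le Ck$.

Define $U_\omega=\sum_IR_\omega(1_Ih)$, summing over unit cubes. Since $A>n$, Lemma 9 shows that the sum converges locally. It also shows that for every unit cube $I$,
$$\int_{I\times\mathbb R}\big((\eta+\beta)|U|^2+\beta k^{-2}|\nabla U|^2\big)\le C.\tag{11}$$
We have $(P-i\eta-i\Lambda\beta)U=h$. Since $R_\omega$ is symmetric for the bilinear pairing, $\int U_\omega\zeta=\int h\,R_\omega\zeta$ for $\zeta\in C_c^\infty$. In particular $U$ is covariant under translations in $x$.

Fix an even $\varphi_0\in C_c^\infty(\mathbb R^n)$ with integral one. For $\tau\ge1$ put
$$\Phi_\omega=[\mathcal L_0,\chi_\tau]U_\omega,\qquad Z^\pm(\omega)=\pm\frac i2\iint\varphi_0(x)e^{\mp ikt}\Phi_\omega\,dx\,dt,\qquad\lambda^\pm=\mathbb EZ^\pm .$$

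**Lemma 10.**

(a) We have $|Z^\pm|\le C_\tau$ and $\|Z^\pm\|_{C^\gamma}\le C_\tau k$, for some $\gamma=\gamma(n)>0$.

(b) If $\tau$ is large and $\epsilon e^\tau$ is small, then $|\lambda^+|+|\lambda^-|\ge\frac12$.

*Proof.* (a) The first bound follows from (11). Integrating by parts in $t$, we can write $Z^\pm=\int h\,R_\omega\zeta$. Here $\zeta$ is smooth, is supported in a compact set depending only on $\tau$, and has $C^1$ norm at most $C_\tau k$.

Let $h_\varrho$ be $h$ smoothly cut off at $|x|\approx\varrho$. By Lemma 9, replacing $h$ by $h_\varrho$ changes $Z^\pm$ by at most $C_\tau/\varrho$, for every $\omega$. Call the modified quantity $Z_\varrho$.

For functions on $X$ write $f^g=f\circ g^{-1}$. Let $R^g$ be $R=R_\omega$ with $\beta$ replaced by $\beta^g$. Then $Z_\varrho(g^{-1}\omega)=\int h_\varrho^gR^g\zeta^g$, and the resolvent identity gives
$$Z_\varrho(g^{-1}\omega)-Z_\varrho(\omega)=\int(h_\varrho^g-h_\varrho)R\zeta+\int h_\varrho^gR(\zeta^g-\zeta)+i\Lambda\int(R^gh_\varrho^g)(\beta^g-\beta)R\zeta^g .$$
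Let $|g|\le1$. The function $1/y$ is a linear form in the hyperboloid model, and $\beta=(1+1/y)^{-1}$. Therefore
$$|\beta^g-\beta|\le C|g|\,\beta\beta^g\cosh d(o,p)\le C|g|\,w_1w_1^g,\qquad w_1=\beta^{1/2}\langle p\rangle .$$
On the supports of $h_\varrho$ and $h_\varrho^g$, all the weights are bounded by powers of $\varrho$. Lemma 9 now bounds each of the three terms by $C_\tau k\varrho^{C(n)}|g|$. Choose $\varrho=|g|^{-1/(C(n)+1)}$.

(b) By stationarity, $u=\mathbb EU$ and $\mathfrak r=i\eta u-k^{-1}\mathbb E(VU)$ depend only on $t$. The function $v=u-\chi v_0$ satisfies $(\mathcal L_0-i\Lambda\beta)v=\mathfrak r$. By (11),
$$\int\beta\,(|v|^2+|v'/k|^2)\,dt\le C,\qquad\int\beta\,|\mathfrak r|^2dt\le C\epsilon^2 .$$
Integrate the second identity in (6) from $-\infty$ to $\tau$. The absorbing term is negative, so
$$|\alpha_+[v](\tau)|^2\le|\alpha_-[v](\tau)|^2+C\epsilon e^\tau .$$

Integration by parts gives $\lambda^\pm=\int\chi_\tau'\,\alpha_\pm[u]\,dt$. By (6), $\alpha_\pm[u]$ varies on $[\tau,\tau+1]$ by at most $C(e^{-\tau/2}+\epsilon e^{\tau/2})$. Together with the asymptotics of $v_0$, these facts give
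$$|\lambda^+-1|\le|\lambda^-|+C\big(e^{-\tau/2}+\epsilon^{1/2}e^{\tau/2}\big).$$
This proves (b). ∎

## 6. Proof of Proposition 4

We choose parameters in this order: $\tau$ large, $\delta$ small, $M$ large and even, $L_0$ large, $c_0$ small. Put
$$L=L_0m,\qquad s=(2M+2)L .$$
For $1\le j\le M+1$ choose $T_j\in[2jL,\,2jL+\pi/k_0]$ with $e^{2ikT_j}=(-1)^j$, and put $S_j=T_j-L\ge L$.

We write $o(1)$ for a quantity that, for fixed $\tau,\delta,M$, becomes arbitrarily small when $L_0$ is taken large and then $c_0$ small, uniformly in $k,\eta,V$. For example, $k^Ce^{-L}=o(1)$ and $\epsilon s=o(1)$.

For a family of sources $F$, we write $F\prec\sigma$ if there is one $K$-invariant random variable $W$ such that
$$\mathcal N(F)\le W\quad\text{for every $\omega$ and every member of the family},\qquad\|W\|_{L^{2m}}\le C_*+\sigma\mathfrak q .$$
Here $C_*$ may depend on $\tau,\delta,M,L_0$, but not on $k,\eta,V$ or $c_0$.

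It suffices to show that $f\prec\frac12$ for the family of unit vectors $f\in L^2(B(o))$. Indeed, this gives $q^\infty\le W$, and hence $q\le W$ because $W$ is $K$-invariant. Since $\mathfrak q$ is finite, we get $\mathfrak q\le2C_*$.

**Step 1: move the source to depth $s$.** Split $f$ into its pieces in layers $-R_0,\dots,R_0-1$. Apply Lemma 7 to each piece with a small tolerance depending only on $n$. We obtain amplitudes $a^\pm$ with
$$f-\mathcal S^+a^+-\mathcal S^-a^-\prec\tfrac14+o(1).\tag{12}$$
By Lemma 7(a), Plancherel's theorem and the compact support of $f$, each $a=a^\pm$ satisfies
$$\|\langle x\rangle^Na\|_2\le C,\qquad|\partial^\gamma a(x)|\le Ck^{n+2}\langle x\rangle^{-N}\quad(|\gamma|\le2).\tag{13}$$
From now on $a$ ranges over all functions satisfying (13). This family is closed under complex conjugation. Interpolation and $k^{1/m}\le e$ give
$$\|\langle x\rangle^Na\|_{L^{r_1}}\le C\qquad\text{when }\ 0\le\tfrac12-\tfrac1{r_1}\le\tfrac3{2m}.\tag{14}$$

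**Step 2: one relation from each absorber.** Let $T=T_j$ with $j\le M$. Put
$$U^T(x,t)=U_{g_{0,T}^{-1}\omega}(e^Tx,t-T),\qquad\beta^T(t)=\beta(t-T),\qquad\Phi^T=[\mathcal L_0,\chi_{T+\tau}]U^T .$$
Then $(P-i\eta-i\Lambda\beta^T)U^T=0$ for $t>T+1$. Hence $\phi=a\,\chi_{T+\tau}U^T$ satisfies
$$(P-i\eta)\phi=a\Phi^T+i\Lambda\beta^T\phi+\chi_{T+\tau}[P,a]U^T.\tag{15}$$

For a function $b(x)$, let $b^\sharp$ equal $\sup_I|b|$ on each grid cube $I$ of side $e^{-T}$. By (13) and (14),
$$|a^\sharp|_*+\|\langle x\rangle^Aa^\sharp\|_2\le C+Ck^{n+2}e^{-T}\le C .$$
Rescale (11), and use the second inequality in (3) with $n/m\le\frac14$. For every $l\ge0$ this gives
$$\|bU^T\|_{T+l}+k^{-1}\|b\nabla U^T\|_{T+l}\le Ce^{3l/4}|b^\sharp|_*.\tag{16}$$

We now estimate three of the terms in (15).

- Since $\beta\le\beta^T$, (2) and the rescaled (11) give $\mathcal N((P-i\eta)\phi)\le C$.
- By (16), $\|\beta^T\phi\|_{T+l}\le Ce^{-l/4}$. Summing over $l=\tau,\tau+1,\dots$ with Lemma 5 gives $\Lambda\beta^T\phi\prec Ce^{-\tau/4}$.
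- We have $[P,a]=-k^{-1}e^{-2t}\big(2\nabla_xa\cdot\nabla_x+\sum_i\partial_{x_i}^2a\big)$. By (13) and (16), the last term in (15) has norm at most $Ck^{n+2}e^{-T}e^{-l/4}$ in layer $T+l$. So that term is $\prec o(1)$.

Therefore $a\Phi^T\prec Ce^{-\tau/4}+o(1)$. Also $\|a\Phi^T\|_{T+\tau}\le Ce^\tau$ by (16).

Apply Lemma 7 with tolerance $\delta$, and set $b_j^\pm=\mathcal A^\pm_{T_j+\tau}(a\Phi^{T_j})$. We obtain
$$\mathcal S^+b_j^++\mathcal S^-b_j^-\prec Ce^{-\tau/4}+Ce^\tau\delta+o(1),\qquad|b_j^\pm|_*\le C_{\tau,\delta}.\tag{17}$$

**Step 3: the high frequencies average out.** Put $\Pi_j=\hat\varphi(e^{-S_j}D_x)$. The Fourier support of $b_j^\pm$ lies in $|\xi|\le C_\delta ke^{T_j+\tau}$. For large $L_0$ this radius is at most $e^{S_{j+1}}$. So
$$(1-\Pi_j)b_j^\pm=(\Pi_{j+1}-\Pi_j)b_j^\pm .$$

Consider the map $(b_j)\mapsto\sum_j(\Pi_{j+1}-\Pi_j)b_j$ on spaces with weight $\langle x\rangle^{2A}$.

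- It is bounded from $\ell^2(L^2)$ to $L^2$. Indeed, the weighted norm is the $H^{2A}$ norm of the Fourier transform, the symbols have uniformly bounded derivatives, and at most two of their supports meet at any point.
- It is bounded from $\ell^1(L^\infty)$ to $L^\infty$, because the $\Pi_j$ are uniformly bounded on weighted $L^\infty$.

By complex interpolation it is bounded from $\ell^{r'}(L^r)$ to $L^r$, where $1/r'=1-1/r\le\frac34$. By (5), for any unimodular numbers $\varepsilon_j$,
$$\mathcal S^\pm\Big(\frac1M\sum_{j=1}^M\varepsilon_j(1-\Pi_j)b_j^\pm\Big)\prec C_{\tau,\delta}M^{-1/4}.\tag{18}$$

**Step 4: the low frequencies reproduce $a$.** Write $T=T_j$ and $S=S_j$, and fix a sign. In the variable $\xi=e^{-S}D_x$, the operator $\Pi_j\mathcal A^\pm_{T+\tau}$ has symbol
$$e^{\mp ik(T+\tau)}\hat\varphi(\xi)\,\mathcal A^\pm(e^{-L-\tau}\xi).$$
Replace the last factor by $\hat\varphi_0(e^{-L}\xi)\mathcal A^\pm(0)$. This changes the symbol and its derivatives up to order $N$ by at most $C_\delta e^{-L}$. By Lemma 6 and (3), up to an error that is $o(1)$ in the norm $|\cdot|_*$,
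$$\Pi_jb_j^\pm=e^{\mp ikT}\,\Pi_j\hat\varphi_0(e^{-T}D_x)(a\Psi),\qquad \Psi(x)=\pm\tfrac i2\int e^{\mp ik(t-T)}\Phi^T(x,t)\,dt .$$

The convolution kernel here is $e^{nS}\varphi_1(e^Sx)$, with $\varphi_1$ in a bounded set of Schwartz functions. By (11), the averages of $|\Psi|$ over cubes of side $e^{-T}$ are at most $C_\tau$. So by (13), moving $a$ outside the convolution causes a pointwise error at most $C_\tau k^{n+2}e^{-S}\langle x\rangle^{-N}$.

By translation covariance, $\hat\varphi_0(e^{-T}D_x)\Psi(x)=Z^\pm(g_{x,T}^{-1}\omega)$. Also $g_{x,S}\,g_{x',L}=g_{x+e^{-S}x',T}$. Let $Y$ and $Y^*$ be given by Lemma 8 for $Z=Z^\pm$. We have shown that
$$\big|\Pi_jb_j^\pm-e^{\mp ikT}aY_j\big|_*=o(1),\qquad Y_j(x):=Y(g_{x,S}^{-1}\omega),\tag{19}$$
uniformly in $\omega$ and $a$.

If $\hat I$ is a cell of layer $S$ and $x\in I$, then $|Y_j(x)-\lambda^\pm|\le\inf_{\hat I}Y^*_\omega$. Apply Hölder's inequality with $\frac1r=\frac1{r_1}+\frac1{2m}$, followed by (14) and (4):
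$$|a(Y_j-\lambda^\pm)|_*\le C\,\|\langle x\rangle^{-1}(Y_j-\lambda^\pm)\|_{L^{2m}(\mathbb R^n)}\le C\mathcal D,\qquad\mathcal D:=\Big(\int(Y^*_\omega)^{2m}\,d\nu_S\Big)^{1/(2m)}.$$
The variable $\mathcal D$ is $K$-invariant and does not depend on $a$. By Lemma 10(a), both $Y^*$ and $\mathcal D$ are at most $C_\tau$. Hence Lemma 8 gives
$$\|\mathcal D\|_{L^{2m}}=\|Y^*\|_{L^{2m}}\le C_\tau\big(k^2e^{-\kappa'L}\big)^{1/(2m)}\le C_\tau e^{-\kappa'L_0/2}=o(1).$$
By (10),
$$\|\mathcal DQ_s\|_{L^{2m}}\le\mathfrak q\,\|\mathcal D\|_{L^{2m}}+C_\tau\|\tilde Q\|_{L^{2m}}=o(1)\,\mathfrak q .$$
Together with (5) and (19), this proves
$$\mathcal S^\pm\big(\Pi_jb_j^\pm-e^{\mp ikT_j}\lambda^\pm a\big)\prec o(1).\tag{20}$$

**Step 5: conclusion.** Multiply (17) by $e^{ikT_j}$ and average over $1\le j\le M$. Use (18) and (20) to replace $b_j^\pm$ by $e^{\mp ikT_j}\lambda^\pm a$. The $\mathcal S^-$ terms then cancel, because $\sum_je^{2ikT_j}=\sum_j(-1)^j=0$. With the multipliers $e^{-ikT_j}$, the $\mathcal S^+$ terms cancel instead. So for both signs,
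$$\lambda^\pm\mathcal S^\pm a\prec\sigma,\qquad\sigma=Ce^{-\tau/4}+Ce^\tau\delta+C_{\tau,\delta}M^{-1/4}+o(1).$$

By Lemma 10(b), one of the numbers $|\lambda^\pm|$ is at least $\frac14$. We have $\overline{\mathcal S^+a}=\mathcal S^-\bar a$, and $\mathcal N$ is invariant under conjugation. Hence $\mathcal S^\pm a\prec4\sigma$ for both signs. By (12),
$$f\prec\tfrac14+8\sigma+o(1).$$
Choosing the parameters in the stated order makes the right side at most $\frac12$. Every smaller $c_0$ works with the same $C_*$. ∎

## 7. Proof of the theorems

In this section functions are regarded as functions on $X$.

*Proof of Theorem 2.* Take $c=c_0/(4n)$ and $\eta=\eta'/k$, so that $(H_\omega-z)^{-1}=k^{-1}(P-i\eta)^{-1}$. Let $f\in L^2(B(o))$ be a unit vector, and put
$$\psi=(P-i\eta)^{-1}f,\qquad J=\eta^{1/2}\|\psi\|_2 .$$
Then $J^2=\operatorname{Im}\int\psi\bar f\le\|\psi\|_{L^2(B(o))}$.

Given $p\in X$, choose coordinates in which $p=(0,e^{-d})$, where $d=d(o,p)$. On $B(o)$ we then have $\rho_p\le Ce^{-d}$ and $\beta_p\ge1/C$. Since $P\psi=f+i\eta\psi$, (1) gives
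$$\|\psi\|_{L^2(B(p))}\le Cq_\omega(p)\big(J+e^{-A\,d(o,p)}\big).\tag{21}$$
At $p=o$ this implies $\|\psi\|_{L^2(B(o))}\le C(1+q^2)$, for every $f$. The upper bound follows from Proposition 4, since $2m\ge4$.

For the lower bound let $v=y^{n/2+ik}$. It solves $(\Delta-n^2/4-k^2)v=0$, and $|v|+k^{-1}|\nabla v|\le Ce^{nd/2}$, where $d=d(o,\cdot)$. The number $c_1=\|v\|_{L^2(B(o))}$ does not depend on $k$.

Take $f=1_{B(o)}\bar v/c_1$ and $\vartheta=1-\chi(d-s_0)$, with $s_0>R_0$. Then
$$c_1=\int f\,\vartheta v=\int\psi\,(P-i\eta)(\vartheta v),$$
and
$$|(P-i\eta)(\vartheta v)|\le Ce^{nd/2}\,(\epsilon+1_{d\ge s_0})\,1_{d\le s_0+1}.$$
Cover $X$ by balls $B(p)$ with bounded overlap, apply (21), and take expectations. Volume grows like $e^{nd}$ and $A=2n$, so Proposition 4 gives
$$c_1\le C_{s_0}(\mathbb EJ^2)^{1/2}+C\big(\epsilon+e^{-ns_0/2}\big).$$
Fix $s_0$ large and decrease $c_0$ if necessary. Then $\mathbb EJ^2\ge1/C$, which gives the lower bound. ∎

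*Proof of Theorem 1.* The function $k/\log(e+k)$ is increasing, so Theorem 2 applies for every $k\ge k_1$. Let $\mathcal J\subset(n^2/4+k_1^2,\infty)$ be a bounded open interval with rational endpoints.

Let $f\in L^2(B(p))$ for some $p$. By stationarity, the upper bound and Fatou's lemma, almost surely
$$\liminf_{j\to\infty}\int_{\mathcal J}\big|\langle f,(H_\omega-E-i/j)^{-1}f\rangle\big|^2\,dE<\infty .$$
The Poisson integrals of the spectral measure of $f$ are therefore bounded in $L^2(\mathcal J)$ along a subsequence. They converge weakly to that measure, so the measure has an $L^2$ density on $\mathcal J$. Countably many such $f$ span a dense subspace of $L^2(X)$. Hence $H_\omega$ almost surely has no singular spectrum in $\mathcal J$.

The event that $\mathcal J$ misses the spectrum is $G$-invariant. A spectral gap implies ergodicity, so this event has probability $0$ or $1$. If the probability were $1$, then at the midpoint $E$ of $\mathcal J$ we would have, almost surely,
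$$\|\operatorname{Im}(H_\omega-E-i\eta')^{-1}\|\le4\eta'/|\mathcal J|^2 .$$
As $\eta'\to0$ this contradicts the lower bound in Theorem 2. So almost surely the spectrum meets every such interval $\mathcal J$. Being closed, it contains the whole half-line. ∎
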